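\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\def\dem{\noindent{\em Proof:}\ }
\def\qed{\hfill$\square$\medskip}
\def\CC{\mathcal C}\def\KK{\mathcal K}\def\TT{\mathcal T}
\def\BB{\mathcal B}\def\St{\mathcal S}\def\OO{\mathcal O}
\def\cc{\mathfrak c}\def\Om{\Omega}\def\Th{\Theta}\def\vp{\varpi}
\def\ccu{C_c^\infty(N\backslash G,\psi)}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\title{Transfer of Kloosterman integrals to stable orbital integrals
on a split reductive $p$-adic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ and let $G$ be a split connected
reductive group over $F$, identified with its group of $F$-points. Fix a Borel
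subgroup $B=TN$ with modulus $\delta$, a representative $w$ of the longest
element of the Weyl group, and a non-degenerate character $\psi$ of $N$.

A function $f$ in the Harish-Chandra Schwartz space $\CC(G)$ has two kinds of
orbital integrals. Those of the Kuznetsov formula are the Kloosterman integrals
$$\Om_f(t)=\int_{N\times N}f(n_1wtn_2)\,\psi(n_1n_2)^{-1}\,dn_1\,dn_2,\qquad t\in T.$$
They form a space $\KK$ of functions on $T$. Those of the stable trace formula
are recorded by the image $\chi_*f$ of the measure $f\,dg$ under the Steinberg
map $\chi:G\to G/\!/G$. We restrict $\chi_*f$ to the image $\cc$ of the strongly
regular set, and we put $\St=\chi_*C_c^\infty(G)$.

The purpose of this article is to construct an explicit integral operator which
carries the first kind to the second, for every $G$.

Delorme's Paley--Wiener theorem [D] shows that Whittaker functions have a Fourier
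theory parallel to that of functions on the group. One expects more: each
tempered $L$-packet should have exactly one generic member ([Sh], Conjecture
9.4), so that Whittaker analysis and stable analysis have the same spectrum.
Sakellaridis has proposed to realize such coincidences on orbital integrals, by
transfer operators which satisfy a matching theorem, a fundamental lemma and
character identities. He did this for $SL(2)$ [Sa1], where the operator underlies
Rudnick's thesis [Ru], and for spherical varieties of rank one [Sa2]. To my
knowledge the only higher rank case of the present comparison to have been
announced is $GL(n)$, by Sakellaridis and Wan. The method of [Sa1] is
Rankin--Selberg unfolding, which is not available for a general group.

Write $N$ as an increasing union of compact open subgroups $N_k$. For a function
$\varphi$ on $\cc$ put
\begin{equation}\label{kernel}
\BB\varphi(t)=\lim_{k\to\infty}\int_{N_k}\varphi\big(\chi(wtn)\big)\,\psi(n)\,dn ,
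\end{equation}
the limit being taken in distributions on $T$.

\medskip\noindent{\bf Main Theorem.} {\em For $\varphi\in C_c^\infty(\cc)$ the
limit $\BB\varphi$ exists and is a function. For every $\Om\in\KK$ the integral
$$\langle\TT\Om,\varphi\rangle=\int_T\Om(t)\,\BB\varphi(t)\,\delta(t)\,dt$$
converges absolutely, and $\TT\Om$ belongs to $\chi_*\CC(G)$. The operator $\TT$
pulls a stable tempered character back to the corresponding combination of the
Bessel distributions of its generic constituents. It maps a Paley--Wiener
subspace $\KK^+$ of $\KK$ into $\St$. It satisfies the fundamental lemma for the
whole spherical Hecke algebra, with the basic function attached to
$L(1,\pi,\Ad)$.}

\medskip
The precise statement is Theorem \ref{main}. It involves no hypothesis on $p$ or
on the root system, and no local Langlands correspondence. We then prove (Theorem
\ref{match}) that $\TT:\KK^+\to\St$ is bijective whenever the discrete series of
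the Levi subgroups fall into stable packets with one generic member each. This
applies to $GL(n)$ and, by Arthur's classification, to $Sp(2n)$ and $SO(2n+1)$.

Two things are not proved here. The first is bijectivity for every $G$. We show
that it would imply Shahidi's conjecture in a strong form, and we do not prove
that conjecture. The second is a global Poisson summation formula for $\TT$.

Here is the plan of the proof. Lapid and Mao [LM] showed that Whittaker integrals
of matrix coefficients stabilize uniformly; see also [SV], \S6.3. It follows at
once that each invariant distribution $\Th$ has a Whittaker average $\Th^\psi$.
This defines a transfer, but in terms of $f$ and not of $\Om_f$. The work lies in
showing that $\Th^\psi(f)$ is an absolutely convergent integral of $\Om_f$,
although the $N_k$-integrals become singular near the smaller Bruhat cells. We
start from a Parseval formula for Kloosterman integrals (Proposition
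\ref{parseval}). This is the local Kuznetsov trace formula, due to
Beuzart-Plessis [BP]; our proof of it also gives a localized inequality (Lemma
\ref{local}). That inequality yields the following.

\medskip\noindent{\bf Proposition.} {\em If the tempered invariant distribution
$\Th$ involves finitely many components of the tempered dual, then $\Th^\psi$ is
given by a function on $T$. This function is square integrable up to the smaller
Bruhat cells, with polynomial growth at infinity.}

\medskip
For a character, the local integrability of $\Th^\psi$ is the question studied in
[Ba], [Ch], [Mi] and [CCL]. We need the quantitative form above, and we need it
for $\Th=\varphi\circ\chi$. Our proof does not use these papers.

Let us spell out the case $G=SL(2)$, with $\psi$ unramified. For
$t=\mathrm{diag}(a,a^{-1})$ and $n$ with entry $x$, the trace of $wtn$ is $ax$.
Hence $\BB\varphi(t)=|a|^{-1}\int\varphi(c)\psi(c/a)\,dc$, and $\TT\Om$ has
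density
$$(1-q^{-2})^{-1}\int_F\Om(1/y)\,|y|^{-2}\,\psi(cy)\,dy ,$$
where $q$ is the order of the residue field. This is the Fourier transform of
[Ru] and [Sa1]. For large $|a|$ the basic function equals $(1-q^{-2})|a|^{-2}$.
So its transfer has total mass $1$, as the fundamental lemma requires.

\section{Notation, definitions}

\subsection{}
Let $\OO$ be the ring of integers of $F$ and $\vp$ a uniformizer. We take a
Chevalley model of $G$, put $K=G(\OO)$, and choose $w$ in $K$. The letters $H,H'$
denote $K$ or one of its principal congruence subgroups, and $e_H$ is the Haar
probability measure of $H$. The groups $N_k$ are chosen normalized by $T(\OO)$.
The subgroup of $N$ generated by the non-simple root groups is denoted by $N'$.

Let $\Lambda$ be the cocharacter lattice of $T$, with a Weyl-invariant norm. For
$g\in K\vp^aK$ put $\sigma(g)=1+|a|$. Let $\Xi$ be Harish-Chandra's function. If
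$a$ stays within bounded distance of the dominant cone, then ([W], I.1 and II.1)
\begin{equation}\label{xi}
c\,\delta(\vp^a)^{1/2}\le\Xi(\vp^a)\le C\delta(\vp^a)^{1/2}(1+|a|)^d,\qquad
\vol(K\vp^aK)\ge c\,\delta(\vp^a)^{-1}.
\end{equation}
Here and below $c,C,d$ are positive constants which may change from line to line.
The space $\CC_H$ consists of the bi-$H$-invariant functions for which all the
seminorms $p_d(f)=\sup|f|\,\Xi^{-1}\sigma^d$ are finite, and
$\CC(G)=\bigcup_H\CC_H$. A tempered distribution is a linear form which is
continuous on each $\CC_H$. Convolution is written as a product.

A Whittaker function satisfies $U(ng)=\psi(n)U(g)$. If it is right $H$-invariant,
then (see [D], \S3)
\begin{equation}\label{cone}
U(\vp^ak)=0\ \text{ for all }k\in K,\quad\text{unless }
\langle\alpha,a\rangle\ge-C_H\text{ for all simple }\alpha .
\end{equation}
We put
$$W_f(g)=\int_Nf(ng)\psi(n)^{-1}dn,\qquad \Om[U](t)=\int_NU(wtn)\psi(n)^{-1}dn,$$
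so that $\Om_f=\Om[W_f]$. For $f\in\CC(G)$ one has
$|W_f(\vp^ak)|\le C_d\,\delta(\vp^a)^{1/2}(1+|a|)^{-d}$ for all $d$, and the
double integral defining $\Om_f$ converges absolutely ([W], Proposition II.4.5
and Lemme II.4.2).

\subsection{Choice of measures}
The groups $K$ and $N(\OO)$ have volume $1$. The measure $dt$ is fixed by
$dg=\delta(t)\,dn_1\,dt\,dn_2$ on $NwTN$. Norms and scalar products of functions
on $T$ refer to $\delta(t)dt$. Those of Whittaker functions refer to
$$\int_{N\backslash G}u=\sum_{a\in\Lambda}\delta(\vp^a)^{-1}\int_Ku(\vp^ak)\,dk
=\int_T\int_Nu(wtn)\,dn\,\delta(t)\,dt .$$

\subsection{Tempered representations}
Consider the conjugacy classes of pairs $(M,\tau)$, where $M$ is a Levi subgroup
and $\tau$ a discrete series of $M$. Let $I(\tau)$ be the unitarily induced
representation of $G$. A {\em component} is the set of twists of one $\tau$ by
the compact torus of unitary unramified characters of $M$. A function on the set
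of classes is called {\em smooth} (resp.\ {\em polynomial}) if it is supported on
finitely many components and is smooth (resp.\ polynomial) in the twisting
character.

We use Harish-Chandra's Plancherel theorem in the following form ([W], VII.2.5
and VIII.1). An element $f\in\CC(G)$ is determined by the operators $I(\tau)(f)$.
The function $\tr I(\tau)(f)$ is smooth, and
$f(1)=\int\tr I(\tau)(f)\,d\mu(\tau)$ for a measure $\mu$ of full support. Each
smooth function $\zeta$ defines a continuous operator $f\mapsto\zeta f$ on
$\CC(G)$, which multiplies $I(\tau)(f)$ by $\zeta(\tau)$.

A representation is {\em generic} if it has a non-zero linear form on which $N$
acts by $\psi^{-1}$. For $I(\tau)$ these forms make up a space of dimension at
most one, and the dimension is constant on each component ([Shl], [Ro]). Let $\Pi$
be the set of classes for which $I(\tau)$ is generic. Taking the generic
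constituent identifies $\Pi$ with the set of generic irreducible tempered
representations.

\subsection{Invariant distributions}
We use the following three results.

(A) Regular semisimple orbital integrals are tempered distributions, uniformly on
compact sets of regular elements. A tempered character is given on $\CC(G)$ by an
absolutely convergent integral against a locally integrable function [Cl].

(B) If all tempered characters vanish on $f\in\CC(G)$, so do its regular
semisimple orbital integrals ([Ka] for $C_c^\infty(G)$; [Ar1], \S4). Let $\Phi$
be a function on the irreducible tempered representations, extended additively.
Suppose that it is supported on finitely many components, and that it is
polynomial along the induced representations of the unitary unramified twists of
each irreducible tempered representation of each Levi subgroup. Then
$\Phi(\pi)=\tr\pi(h)$ for some $h\in C_c^\infty(G)$ ([BDK]; [Ar2], \S4).

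(C) A tempered virtual character is {\em stable} if it has the form
$\theta\circ\chi$ on the strongly regular set. Parabolic induction preserves
stability. If $h\in C_c^\infty(G)$ is annihilated by all characters induced from
stable elliptic tempered virtual characters of Levi subgroups, $G$ included, then
$\chi_*h=0$ ([Ar2], Theorems 6.1 and 6.2).

\section{Whittaker averages and the Bessel transform}

Let $\nu_k$ be the measure $\psi(n)dn$ on $N_k$. By [LM], Proposition 2.3, there
is an integer $k(H)$ such that $\pi(e_H\nu_ke_H)$ is independent of $k\ge k(H)$
for every irreducible $\pi$. Irreducible representations separate
$C_c^\infty(G)$. Therefore
$$D_H=e_H\nu_ke_H\in C_c^\infty(G)$$
does not depend on $k\ge k(H)$. For a tempered invariant distribution $\Th$ and
$f\in\CC_H$ we may thus define
\begin{equation}\label{avg}
\Th^\psi(f)=\Th(f\nu_k)=\Th(fD_H),\qquad k\ge k(H).
\end{equation}
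The {\em Bessel transform} of $f$ is the function $\hat f(\tau)=\tr I(\tau)(fD_H)$
on $\Pi$.

\begin{lem}\label{rank}
(i) The operator $I(\tau)(D_H)$ is positive. It has rank at most one, and it is
zero if $\tau\notin\Pi$. For $\pi$ irreducible and tempered, $\tr\pi(fD_H)$ equals
$\hat f(\pi)$ if $\pi$ is generic, and $0$ otherwise.

(ii) For $f\in\CC_H$ and $\tau\in\Pi$ one has
$I(\tau)(D_HfD_H)=\hat f(\tau)\,I(\tau)(D_H)$.

(iii) On a finite union of components of $\Pi$, one has $\hat e_H>0$ for $H$
small enough.

(iv) The Bessel transform maps $\CC(G)$ onto the smooth functions on $\Pi$. It
maps $C_c^\infty(G)$ into the polynomial functions.
\end{lem}

\dem Let $\pi$ be $I(\tau)$ or one of its constituents. Then
$\pi(\nu_k)=\vol(N_k)P_k$, where $P_k$ is an orthogonal projection. For $v$ fixed
by $H$ and all $k\ge k(H)$,
$$\langle\pi(D_H)v,v\rangle=\vol(N_k)\,\|P_kv\|^2 .$$
This is non-negative. It vanishes exactly when $P_kv=0$ for large $k$, that is,
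when $v$ has image zero in the $(N,\psi^{-1})$-coinvariants. These have dimension
at most one, which gives (i), and (ii) follows.

The same argument shows that $\hat e_H(\tau)=\tr I(\tau)(D_H)$ is positive at a
given $\tau\in\Pi$ for $H$ small. This function is continuous, and it increases
as $H$ decreases because $D_H=e_HD_{H'}e_H$ for $H'\subset H$. Compactness gives
(iii).

Given a smooth function $z$ on $\Pi$, choose $H$ as in (iii) for the components
supporting $z$. Then $(z/\hat e_H)e_H$ has transform $z$. The other assertions of
(iv) are clear.\qed

For $\pi\in\Pi$, the form $f\mapsto\hat f(\pi)$ is the Bessel distribution of
$\pi$. We shall see in Proposition \ref{parseval} that $\Om_f$ and $\hat f$
determine each other. We put
$$\KK^+=\{\Om_f:\ f\in\CC(G),\ \hat f\text{ polynomial}\}.$$
This space contains $\Om_f$ for all $f\in C_c^\infty(G)$. It is larger in
general, since no relation is imposed between different tempered components of
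one Bernstein block.

\section{Statement of the main theorem}

Say that $\psi$ is {\em unramified} if its restriction to each simple root group
has conductor $\OO$. In that case, for $\lambda\in\Lambda$ dominant, let
$U_\lambda$ be the right $K$-invariant Whittaker function supported on
$N\vp^\lambda K$ with $U_\lambda(\vp^\lambda)=\delta(\vp^\lambda)^{1/2}$.

Let $V_\lambda$ be the representation of the dual group with highest weight
$\lambda$, and let $d_i$ be the degrees of the basic invariants of the dual Lie
algebra. Kostant's polynomials $m_\lambda$ of generalized exponents [Ko] are
characterized by
\begin{equation}\label{kostant}
\sum_\lambda m_\lambda(u)\tr(s|V_\lambda)=\frac{\prod_i(1-u^{d_i})}{\det(1-u\Ad s)} .
\end{equation}
The {\em basic Whittaker function} is $U^0=\sum_\lambda m_\lambda(q^{-1})U_\lambda$.

\begin{theo}\label{main}
(i) For $\varphi\in C_c^\infty(\cc)$, the limit (\ref{kernel}) exists and is a
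locally square integrable function on $T$. For $f\in\CC_H$ and $k\ge k(H)$,
$$\int_T\Om_f(t)\,\BB\varphi(t)\,\delta(t)\,dt=\langle\chi_*(f\nu_k),\varphi\rangle ,$$
and the integral on the left converges absolutely. It therefore defines a linear
map $\TT:\KK\to\chi_*\CC(G)$.

(ii) Let $\theta\circ\chi=\sum a_\pi\tr\pi$ be a stable tempered virtual
character. Then $\BB\theta$ exists and is a function, and for all $f\in\CC(G)$
$$\langle\TT\Om_f,\theta\rangle=\sum_{\pi\ \mathrm{generic}}a_\pi\hat f(\pi)
=\int_T\Om_f(t)\,\BB\theta(t)\,\delta(t)\,dt ,$$
the integrals being absolutely convergent.

(iii) One has $\TT\KK^+\subset\St$.

(iv) Suppose $\psi$ unramified and let $h\in C_c^\infty(K\backslash G/K)$. Then
$\Om[U^0h]$ belongs to $\KK^+$, and
$$\TT\,\Om[U^0h]=\chi_*h .$$
\end{theo}

\section{Scalar product of Kloosterman integrals}

\subsection{The geometric side}
Let $\rho$ denote right translation. The spherical spectrum of $L^2(N\backslash G)$
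consists of unitary principal series, whose spherical functions are bounded by
$\Xi$. If $U$ is right $H$-invariant, majorize $|U|$ by
$g\mapsto\sup_{k\in K}|U(gk)|$. This gives
\begin{equation}\label{herz}
\langle\rho(g)|U|,|U|\rangle\le[K:H]\,\Xi(g)\,\|U\|^2 .
\end{equation}

Let $T_1$ be an open subgroup of $T(\OO)$, with its probability measure. Put
$$\psi^s(n)=\psi(sns^{-1}),\qquad \psi_1=\int_{T_1}\psi^s\,ds .$$
The simple roots map $T_1$ onto an open subgroup of a product of copies of
$F^\times$. Hence $\psi_1$ vanishes outside $N_1N'$, for a compact subset
$N_1\subset N$ which depends only on $T_1$. By Lemma \ref{conv} of the appendix,
there is $\eta\in(0,1)$ such that
\begin{equation}\label{int}
\int_{N_1N'}\Xi(n)^{1-\eta}\,dn<\infty .
\end{equation}

\begin{lem}\label{geom}
Let $U,U'\in\ccu$ be right $T_1$-invariant. Then $\Om[U]$ and $\Om[U']$ are
square integrable, and
$$\langle\Om[U],\Om[U']\rangle=\int_N\overline{\psi_1(n)}\,\langle\rho(n)U,U'\rangle\,dn
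=\lim_k\,\langle U\nu_k,U'\rangle .$$
\end{lem}

\dem By polarization we may take $U'=U$. The set $NwtN$ is closed in $G$, being
an orbit of a unipotent group. So $n\mapsto U(wtn)$ has compact support. Put
$$A(t,s)=\int_NU(wtn)\,\psi^s(n)^{-1}\,dn,\qquad s\in T_1 .$$
Since $U(wtn)=U(wts\cdot s^{-1}ns)$, we have $A(t,1)=A(ts,s)$. Thus
$\|A(\cdot,s)\|=\|\Om[U]\|$ for every $s$. On the other hand, for fixed $t$,
$$\int_{T_1}|A(t,s)|^2ds=\int_N\overline{\psi_1(n)}\int_NU(wtn'n)\,\overline{U(wtn')}\,dn'\,dn .$$
Integrate against $\delta(t)dt$. The right side converges absolutely by
(\ref{herz}) and (\ref{int}), and we obtain the first equality.

The function $n\mapsto\langle\rho(n)U,U\rangle$ and the groups $N_k$ are
invariant under conjugation by $T_1$. Hence $\langle U\nu_k,U\rangle$ is the same
integral taken over $N_k$. The second equality follows.\qed

\subsection{The spectral side}

\begin{prop}\label{parseval}
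For $f\in\CC(G)$ one has $\|\Om_f\|^2=\int_\Pi|\hat f|^2\,d\mu$.
\end{prop}

\dem First let $f\in\CC_H$ have compact support. Put $f^*(g)=\overline{f(g^{-1})}$
and $D=D_H$. Unfolding gives, for $k\ge k(H)$,
$$\langle W_f\nu_k,W_f\rangle=\int_N(f\nu_kf^*)(n)\,\psi(n)^{-1}dn=(DfDf^*)(1).$$
By the Plancherel formula and Lemma \ref{rank}, this is $\int_\Pi|\hat f|^2d\mu$.
Lemma \ref{geom} identifies it with $\|\Om_f\|^2$.

For general $f\in\CC_H$ write
\begin{equation}\label{pieces}
f=\sum_{i\ge1}f_i,\qquad f_i=f\cdot1_{\{i\le\sigma<i+1\}} .
\end{equation}
Each $f_i$ is a compactly supported element of $\CC_H$, and $p_d(f_i)$ decreases
rapidly in $i$ for every $d$. Hence so does $\|\Om_{f_i}\|=\|\hat f_i\|_{L^2(\mu)}$.
The series $\sum\Om_{f_i}$ therefore converges in $L^2$. It also converges
pointwise to $\Om_f$, by dominated convergence. The formula passes to the
limit.\qed

\subsection{Localization}
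For a dominant weight $\omega$ of $T$, let $\Delta_\omega$ be the regular function
on $G$ with $\Delta_\omega(n_1wtn_2)=\omega(t)$. Fix a finite set $E$ of
generators of the monoid of dominant weights. For $R\ge0$ put
$$X_R=\{g\in G:\ |\Delta_\omega(g)|\le q^R\text{ for all }\omega\in E\},\qquad
T_R=\{t\in T:\ wt\in X_R\}.$$
The set $X_R$ is open and closed. It is invariant under $N\times N$ and under
right translation by $T(\OO)$. The set $\{\sigma<i+1\}$ lies in $X_{Ci}$. Note
that $T_R$ is not compact in general: the sets $X_R$ contain neighbourhoods of
points of the smaller Bruhat cells.

\begin{lem}\label{local}
Fix $H$. There are $c,C,\varepsilon>0$ such that, for all $R\ge0$, all
$a\in\Lambda$ and every right $H$-invariant Whittaker function $U$ supported on
$N\vp^aK$,
$$\|1_{T_R}\,\Om[U]\|\le C\,\|U\|\,\min\big(1,q^{-\varepsilon(c|a|-R)}\big).$$
\end{lem}

\dem The function $U^R=1_{X_R}U$ lies in $\ccu$. It is right invariant under
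$T_1=T\cap H$, and $\Om[U^R]=1_{T_R}\Om[U]$. The number
$|\langle\rho(n)U^R,U^R\rangle|$ is at most $\|U^R\|^2$. By (\ref{herz}) it is
also at most $C\,\Xi(n)\|U\|^2$. Take a weighted geometric mean of the two bounds.
Lemma \ref{geom} and (\ref{int}) then give
$$\|\Om[U^R]\|^2\le C\,\|U^R\|^{2\eta}\,\|U\|^{2-2\eta}.$$
Since $U$ is right $H$-invariant,
$$\|U^R\|^2\le[K:H]\,\|U\|^2\,\vol\{k\in K:\ \vp^ak\in X_R\}.$$

We may assume $U\ne0$. By (\ref{cone}), $a$ is then within bounded distance of
the dominant cone. So some $\omega\in E$ satisfies
$\langle-w\omega,a\rangle\ge c|a|-C$. Now
$$|\Delta_\omega(\vp^ak)|=q^{\langle-w\omega,a\rangle}|\Delta_\omega(k)| .$$
Hence $\vp^ak\in X_R$ forces $|\Delta_\omega(k)|\le q^{R-c|a|+C}$. Finally
$\Delta_\omega$ is a non-zero regular function on a smooth connected variety. By
Weierstrass preparation, $\{k\in K:|\Delta_\omega(k)|\le x\}$ has volume at most
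$Cx^{\varepsilon'}$ for some $\varepsilon'>0$.\qed

\section{Bessel functions of invariant distributions}

\begin{lem}\label{temp}
Let $\Th$ be a tempered invariant distribution, and fix $H$. There are $C,d$ such
that every right $H$-invariant $h\in C_c^\infty(G)$ satisfies
$$|\Th^\psi(h)|\le C\sum_{a\in\Lambda}(1+|a|)^d\,\|1_{N\vp^aK}W_h\| .$$
\end{lem}

\dem If $W_h=0$, then $\nu_kh=0$ for large $k$, so that
$\Th^\psi(h)=\Th(\nu_kh)=0$. Thus $\Th^\psi(h)$ depends only on $W_h$.

Consider the double cosets $NxH$, with $x=\vp^ak$ and $k\in K$, which support a
non-zero right $H$-invariant Whittaker function. For each $a$ there are at most
$[K:H]$ of them. By (\ref{cone}) we can choose a congruence subgroup $H'\subset H$
such that $\psi$ is trivial on $H'\cap N$, and such that
$\vp^{-a}(H'\cap\bar B)\vp^a\subset H$ for all the $a$ which occur. Here $\bar B$
is the opposite Borel subgroup.

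Let $y_x$ be the characteristic function of $H'xH$ divided by its volume. The
factorization $H'=(H'\cap N)(H'\cap\bar B)$ shows that $W_{y_x}$ is equal to the
Whittaker average of $1_{xH}/\vol(H)$. This function is supported on $NxH$, and
its value at $x$ is $\delta(\vp^a)\vol(N\cap H)/\vol(H)$. Hence
$\|W_{y_x}\|\ge c\,\delta(\vp^a)^{1/2}$. Also $\vol(H'xH)\ge c\vol(KxK)$, so
(\ref{xi}) gives
$$p_d(y_x)\le C\,\delta(\vp^a)^{1/2}(1+|a|)^d .$$
The form $\Th^\psi$ is continuous on $\CC_{H'}$, by (\ref{avg}). Therefore
$|\Th^\psi(y_x)|\le C(1+|a|)^d\|W_{y_x}\|$ for some $d$. It remains to expand
$W_h$ in the orthogonal family $(W_{y_x})$.\qed

We say that a tempered invariant distribution $\Th$ has {\em finite type} if
$\Th(f)=\Th(1_Yf)$ for all $f$, where $Y$ is some finite union of components.
Tempered virtual characters have finite type.

\begin{prop}\label{reg}
Let $\Th$ have finite type. There is a function $j_\Th$ on $T$ such that
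$\|1_{T_R}j_\Th\|\le C(1+R)^d$ for all $R\geq 0$, and such that
\begin{equation}\label{repr}
\Th^\psi(f)=\int_T\Om_f(t)\,j_\Th(t)\,\delta(t)\,dt,\qquad f\in\CC(G).
\end{equation}
The integral converges absolutely. If $\Th$ is a locally integrable function,
then in the sense of distributions on $T$
$$j_\Th(t)=\lim_k\int_{N_k}\Th(wtn)\,\psi(n)\,dn .$$
\end{prop}

\dem The first step replaces $f$ by a function of fixed level. By Lemma
\ref{rank} (iii), choose $H$ with $\hat e_H>0$ on $Y\cap\Pi$. Let $\zeta$ be
$1/\hat e_H$ on $Y\cap\Pi$ and $0$ elsewhere. Put $\Th'(f)=\Th(\zeta f)$. This is
a tempered invariant distribution.

Let $f\in\CC_{H'}$ have compact support, where $H'\subset H$ is arbitrary, and put
$D=D_{H'}$. By Lemma \ref{rank} (i) and (ii), the functions $\zeta(fDe_HD)$ and
$1_Y(fD)$ act in the same way on every $I(\tau)$. So they are equal, and
$$\Th^\psi(f)=\Th'^\psi(h),\qquad\text{where }h=fDe_H=f\nu_ke_H\quad(k\ge k(H')).$$
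The function $h$ is right $H$-invariant, and $H$ does not depend on $f$.

Suppose now that $\Om_f$ is supported on $T_R$. Let $U$ be a right $H$-invariant
Whittaker function supported on $N\vp^aK$. By Lemma \ref{geom},
$$\langle W_h,U\rangle=\lim_k\langle W_f\nu_k,U\rangle=\langle\Om_f,1_{T_R}\Om[U]\rangle .$$
Take $U=1_{N\vp^aK}W_h$ and apply Lemma \ref{local}. We get
$$\|1_{N\vp^aK}W_h\|\le C\,\|\Om_f\|\,\min\big(1,q^{-\varepsilon(c|a|-R)}\big).$$
Apply Lemma \ref{temp} to $\Th'$ and sum over $a$. With constants which do not
depend on $f$ or $R$,
\begin{equation}\label{key}
|\Th^\psi(f)|\le C(1+R)^d\,\|\Om_f\| .
\end{equation}

Every $\Om\in C_c^\infty(T)$ is a Kloosterman integral. Indeed, choose
$u\in C_c^\infty(N)$ with $\int u\psi^{-1}=1$ and put
\begin{equation}\label{lift}
f(n_1wtn_2)=u(n_1)\,\Om(t)\,u(n_2).
\end{equation}
So the functions $\Om_f$ to which (\ref{key}) applies are dense in $L^2(T_R)$. The
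Riesz theorem gives a unique element of $L^2(T_R)$ which represents $\Th^\psi$ on
them, and its norm is at most $C(1+R)^d$. By uniqueness these elements are the
restrictions of one function $j_\Th$. This proves (\ref{repr}) for
$f\in C_c^\infty(G)$.

For $f\in\CC(G)$ use (\ref{pieces}). The function $\Om_{f_i}$ is supported on
$T_{Ci}$ and its norm decreases rapidly. Hence
$\sum_i\int_T|\Om_{f_i}j_\Th|\,\delta\,dt$ is finite. Summing (\ref{repr}) over the
$f_i$ gives (\ref{repr}) for $f$, with absolute convergence.

Finally, let $\Th$ be a function and let $f$ be as in (\ref{lift}). Take $k$ large,
with $N_k$ containing the support of $u$. Then
$$\Th^\psi(f)=\int_G\int_{N_k}f(g)\,\Th(gn)\,\psi(n)\,dn\,dg .$$
For $g=n_1wtn_2$ we have $\Th(gn)=\Th(wt\,n_2nn_1)$. The change of variable
$n\mapsto n_2^{-1}nn_1^{-1}$ turns the integral into
$\int_T\Om(t)\int_{N_k}\Th(wtn)\psi(n)\,dn\,\delta(t)dt$. This is the last
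assertion.\qed

\section{Proof of the main theorem}

\subsection{Test functions on the Steinberg base}

\begin{lem}\label{finite}
For $\varphi\in C_c^\infty(\cc)$, the function $\varphi\circ\chi$ is a tempered
invariant distribution of finite type.
\end{lem}

\dem The restriction of $\chi$ to a maximal torus is proper. By Weyl's
integration formula, $\varphi\circ\chi$ is therefore a finite sum of distributions
$$\Th(f)=\int_S\varphi_S(\gamma)\,O_\gamma(f)\,d\gamma .$$
Here $S$ is a maximal torus, $\varphi_S$ is locally constant with compact support
in the strongly regular set, and $O_\gamma$ is the orbital integral. By (A), $\Th$
is tempered.

Let $M$ be the centralizer of the maximal split subtorus $A_M$ of $S$, and let
$f_M\in C_c^\infty(M)$ be the usual descent of $f\in C_c^\infty(G)$. The trace of
$f_M$ on a representation of $M$ is the trace of $f$ on the induced
representation. By descent of orbital integrals, $\Th(f)=\Th^M(f_M)$, where
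$$\Th^M(u)=\int_{A_M\backslash M}\int_Mh(x^{-1}mx)\,u(m)\,dm\,dx$$
for some $h\in C_c^\infty(M)$ supported in the elliptic regular set.

The function $h$ lies in finitely many Bernstein blocks. So there is a finite sum
$e^M$ of idempotents of the Bernstein centre of $M$ such that
$\Th^M(e^Mu)=\Th^M(u)$ for all $u$. Let $e$ be the sum of the idempotents of the
blocks of $G$ induced from those of $e^M$. Suppose that $ef=0$. Then $e^Mf_M$ has
trace zero on every irreducible representation of $M$. By (B) its orbital
integrals vanish, and so $\Th(f)=0$.

Hence $\Th(f)=\Th(ef)$ on $C_c^\infty(G)$. Multiplication by $e$ is multiplication
by $1_Y$, where $Y$ is the union of the finitely many tempered components in the
blocks of $e$. The identity extends to $\CC(G)$ by continuity.\qed

\subsection{End of the proof of Theorem \ref{main}}

(i) Apply Proposition \ref{reg} to $\Th=\varphi\circ\chi$, as Lemma \ref{finite}
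allows. Then $j_\Th=\BB\varphi$, and
$\Th^\psi(f)=\Th(f\nu_k)=\langle\chi_*(f\nu_k),\varphi\rangle$.

(ii) Put $\Th=\theta\circ\chi$. By (i) and (A), we have
$\langle\TT\Om_f,\theta\rangle=\Th(f\nu_k)=\Th^\psi(f)$. Lemma \ref{rank} (i)
evaluates this as $\sum a_\pi\hat f(\pi)$, the sum being over the generic $\pi$.
Proposition \ref{reg} evaluates it as the integral of $\Om_f$ against $\BB\theta$.

(iii) Let $\hat f$ be polynomial, and put $\Phi(\pi)=\tr\pi(f\nu_k)$. Let $\pi_M$
be an irreducible tempered representation of a Levi subgroup $M$. It is a summand
of the representation induced from some discrete series $\tau$ of a Levi subgroup
of $M$. By Rodier's theorem [Ro], the representations of $G$ induced from the
unitary unramified twists of $\pi_M$ are either all generic or all non-generic. In
the second case $\Phi$ vanishes on them. In the first case it is given by $\hat f$
at the corresponding twists of $\tau$, so it is polynomial.

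By (B) there is $h\in C_c^\infty(G)$ with the same tempered traces as $f\nu_k$,
and hence with the same orbital integrals. Thus $\TT\Om_f=\chi_*h$.

(iv) Let $\pi_s$ be the spherical tempered representation with Satake parameter
$s$, and let $\zeta(s)$ be the value of (\ref{kostant}) at $u=q^{-1}$. So
$\zeta(s)=L(1,\pi_s,\Ad)\prod_i(1-q^{-d_i})$. This is a smooth function on the
component of the unramified principal series, and $\zeta(s^{-1})=\zeta(s)$. The
stable Whittaker integral of the spherical function is computed in [LM], \S2. The
result is that $D_K$ acts on the $K$-fixed line of $\pi_s$ by $\zeta(s)^{-1}$.

Put $f^0=\zeta e_K\in\CC_K$. The spherical Whittaker function $W_s$ for
$\psi^{-1}$ is given by
$W_s(\vp^\lambda)=\delta(\vp^\lambda)^{1/2}\tr(s|V_\lambda)$ [CS]. Pairing it with
$f^0$ gives
$$\zeta(s)=\int_Gf^0W_s=\sum_\lambda\delta(\vp^\lambda)^{-1/2}\,
W_{f^0}(\vp^\lambda)\tr(s|V_\lambda).$$
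Compare with (\ref{kostant}) and use the orthogonality of characters. We find
$W_{f^0}=U^0$, so that $\Om[U^0h]=\Om_{f^0h}$.

The functions $f^0hD_K$ and $h$ are bi-$K$-invariant and act in the same way on
each $\pi_s$. So they are equal. It follows that $\widehat{f^0h}$ is the Satake
transform of $h$, which is polynomial. It also follows that
$\TT\Om_{f^0h}=\chi_*(f^0hD_K)=\chi_*h$.\qed

\section{On a conjecture of Shahidi}

Call a discrete series $\tau$ of a Levi subgroup generic if $I(\tau)$ is generic.
Consider the following form of the generic packet conjecture.

\medskip\noindent(S) {\em For each Levi subgroup $M$, $G$ included, the discrete
series of $M$ is partitioned into finite packets. Each packet has exactly one
generic member $\tau$, and it supports a stable virtual character $\Th_\tau$ in
which $\tau$ has coefficient $1$. The $\Th_\tau$ span the stable elliptic tempered
virtual characters of $M$.}

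\medskip
For $GL(n)$ the packets are singletons and (S) is classical. For $Sp(2n)$ and
$SO(2n+1)$, the packets and their stable characters are given by [Ar3], Theorem
2.2.1, and [Mo]. The existence and uniqueness of the generic member are in [Ar3],
\S8.3, [At] and [Va]. In these two cases (S) rests on the same foundations as
[Ar3].

\begin{theo}\label{match}
(i) If (S) holds, then $\TT:\KK^+\to\St$ is bijective.

(ii) If $\TT\KK^+=\St$, then every non-zero stable tempered virtual character of
$G$ has a generic constituent.

(iii) Suppose that $G$ is semisimple and that $\TT$ is injective on $\KK^+$. Then
on any finite set of generic discrete series of $G$, the coefficients of a stable
tempered virtual character can be prescribed arbitrarily.
\end{theo}

\dem (i) Write $I(\Th_\tau)=\theta_\tau\circ\chi$ for the stable character of $G$
induced from $\Th_\tau$. Its only generic constituent is that of $I(\tau)$, with
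coefficient $1$. By Theorem \ref{main} (ii),
\begin{equation}\label{id}
\langle\TT\Om_f,\theta_\tau\rangle=\hat f(\tau),\qquad\tau\in\Pi .
\end{equation}
If $\TT\Om_f=0$, then $\hat f=0$, and $\Om_f=0$ by Proposition \ref{parseval}.

Now let $h\in C_c^\infty(G)$, and put $z(\tau)=I(\Th_\tau)(h)$. By (S), $\Th_\tau$
is the only stable elliptic character whose generic part is $\tau$. So
$\tau\mapsto\Th_\tau$ commutes with conjugation and with unramified twists. Hence
$z$ is well defined on $\Pi$ and polynomial on each component. It is supported on
finitely many components, because $h$ acts non-trivially on finitely many
components and each discrete series lies in one packet.

By Lemma \ref{rank} (iv), $z=\hat f$ for some $f$, and then $\Om_f\in\KK^+$. By
Theorem \ref{main} (iii), $\TT\Om_f=\chi_*h'$ with $h'\in C_c^\infty(G)$. By
(\ref{id}), all the $I(\Th_\tau)$ annihilate $h-h'$. Then (S) and (C) give
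$\chi_*h=\chi_*h'$.

(ii) By Theorem \ref{main} (ii), a stable character without generic constituent
annihilates $\TT\KK^+=\St$. So it is zero.

(iii) Suppose that the assertion fails for a finite set. Then there is a function
$z\ne0$, supported on that set, such that $\sum a_\pi z(\pi)=0$ for every stable
character $\sum a_\pi\tr\pi$. As $G$ is semisimple, each of its discrete series is
a component by itself. So $z$ is polynomial, and $z=\hat f$ with
$0\ne\Om_f\in\KK^+$. Every stable tempered character annihilates $\TT\Om_f\in\St$.
By (C), $\TT\Om_f=0$, which contradicts injectivity.\qed

\section{Appendix: a convergence lemma}

The argument below follows the idea of [SV], Lemma 6.3.1.

\begin{lem}\label{conv}
For $N_1\subset N$ compact, $\Xi^{1-\eta}$ is integrable on $N_1N'$ for some
$\eta>0$.
\end{lem}

\dem For $n\in N$ with $wn\in NtK$, put $v(n)=\delta(t)^{1/2}$. Suppose that
$n\in K\vp^bK$ with $b$ dominant. Then $b$ lies in the coroot lattice, and
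$v(n)\ge\delta(\vp^b)^{1/2}$. So (\ref{xi}) gives
$\Xi(n)\le C_\epsilon\,v(n)^{1-\epsilon}$ for every $\epsilon\in(0,1)$. It is
therefore enough to show that
$$I(s)=\int_{N_1N'}v(n)^{1+s}\,dn$$
converges for some $s<0$. This integral depends only on the adjoint group, so we
assume that $G$ is adjoint.

Enlarge $N_1N'$ to the set where the coordinates $n_\alpha$ along the $r$ simple
roots lie in $\vp^{-m}\OO$, with $m\ge0$. The function $v$ takes its values in the
non-negative powers of $q^{-1/2}$. So $I(s)$ is a power series in $q^{-s/2}$ with
non-negative coefficients. It converges for $s>0$, by the
Gindikin--Karpelevich formula. Let $\psi_0$ be a character of $F$ with conductor
$\OO$. For $s>0$, Fourier inversion on $N/N'=F^r$ gives
$$I(s)=q^{mr}\int_{(\vp^m\OO)^r}J(s,y)\,dy,\qquad
J(s,y)=\int_Nv(n)^{1+s}\,\psi_0\Big(\sum_\alpha y_\alpha n_\alpha\Big)dn .$$

Let $\lambda$ be the dominant coweight with
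$|y_\alpha|=q^{-\langle\alpha,\lambda\rangle}$ for all simple $\alpha$, and let
$\varrho$ be half the sum of the positive roots. The Casselman--Shalika formula
[CS] reads
$$J(s,y)=\prod_{\beta>0}\big(1-q^{-1-s\langle\varrho,\beta^\vee\rangle}\big)
\sum_\kappa q^{-s\langle\varrho,\lambda-\kappa\rangle},$$
where $\kappa$ runs over the weights of $V_\lambda$ with multiplicity. For
$|s|\le1$ this is at most $C\dim V_\lambda\cdot q^{2|s|\langle\varrho,\lambda\rangle}$
in absolute value. The set of $y$ with a given $\lambda$ has measure at most
$q^{-\sum_\alpha\langle\alpha,\lambda\rangle}$. Hence $I(s)$ continues
holomorphically to a neighbourhood of $s=0$.

By Pringsheim's theorem, a power series with non-negative coefficients is singular
at the positive point of its circle of convergence. So the series $I(s)$ converges
for some $s<0$.\qed

\section{References}

\noindent[Ar1] Arthur J., On the Fourier transforms of weighted orbital integrals,
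J. Reine Angew. Math. 452 (1994), 163--217.

\noindent[Ar2] Arthur J., On local character relations, Selecta Math. 2 (1996),
501--579.

\noindent[Ar3] Arthur J., The endoscopic classification of representations:
orthogonal and symplectic groups, AMS Colloq. Publ. 61, 2013.

\noindent[At] Atobe H., On the uniqueness of generic representations in an
$L$-packet, Int. Math. Res. Not. (2017).

\noindent[Ba] Baruch E. M., On Bessel distributions for quasi-split groups, Trans.
Amer. Math. Soc. 353 (2001).

\noindent[BDK] Bernstein J., Deligne P., Kazhdan D., Trace Paley--Wiener theorem
for reductive $p$-adic groups, J. Analyse Math. 47 (1986), 180--192.

\noindent[BP] Beuzart-Plessis R., Multiplicities and Plancherel formula for the
space of nondegenerate Hermitian matrices, arXiv:2008.05036.

\noindent[CCL] Cai L., Chai J., Liu Y., Bessel distributions and Kloosterman sums,
arXiv:2606.29852.

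\noindent[CS] Casselman W., Shalika J., The unramified principal series of
$p$-adic groups II, Compositio Math. 41 (1980), 207--231.

\noindent[Ch] Chai J., Local integrability of Bessel functions on split groups,
arXiv:1610.03616.

\noindent[Cl] Clozel L., Invariant harmonic analysis on the Schwartz space of a
reductive $p$-adic group, in Harmonic analysis on reductive groups, Progr. Math.
101, Birkh\"auser, 1991.

\noindent[D] Delorme P., Th\'eor\`eme de Paley--Wiener pour les fonctions de
Whittaker sur un groupe r\'eductif $p$-adique, arXiv preprint, 2009.

\noindent[Ka] Kazhdan D., Cuspidal geometry of $p$-adic groups, J. Analyse Math.
47 (1986), 1--36.

\noindent[Ko] Kostant B., Lie group representations on polynomial rings, Amer. J.
Math. 85 (1963), 327--404.

\noindent[LM] Lapid E., Mao Z., A conjecture on Whittaker--Fourier coefficients of
cusp forms, J. Number Theory 146 (2015), 448--505.

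\noindent[Mi] Miao X., Bessel functions and Kloosterman integrals on $GL(n)$,
arXiv:2208.01016.

\noindent[Mo] M\oe glin C., Paquets stables des s\'eries discr\`etes accessibles
par endoscopie tordue; leur param\`etre de Langlands, Contemp. Math. 614 (2014).

\noindent[Ro] Rodier F., Whittaker models for admissible representations of
reductive $p$-adic split groups, Proc. Sympos. Pure Math. 26 (1973), 425--430.

\noindent[Ru] Rudnick Z., Poincar\'e series, thesis, Yale University, 1990.

\noindent[Sa1] Sakellaridis Y., Transfer operators and Hankel transforms between
relative trace formulas, I and II, arXiv:1804.02383, arXiv:1805.04640.

\noindent[Sa2] Sakellaridis Y., Functorial transfer between relative trace
formulas in rank 1, Duke Math. J. 170 (2021).

\noindent[SV] Sakellaridis Y., Venkatesh A., Periods and harmonic analysis on
spherical varieties, Ast\'erisque 396 (2017).

\noindent[Sh] Shahidi F., A proof of Langlands' conjecture on Plancherel measures;
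complementary series for $p$-adic groups, Ann. of Math. 132 (1990), 273--330.

\noindent[Shl] Shalika J., The multiplicity one theorem for $GL_n$, Ann. of Math.
100 (1974), 171--193.

\noindent[Va] Varma S., On descent and the generic packet conjecture, Forum Math.
29 (2017).

\noindent[W] Waldspurger J.-L., La formule de Plancherel pour les groupes
$p$-adiques (d'apr\`es Harish-Chandra), J. Inst. Math. Jussieu 2 (2003), 235--333.

\end{document}
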